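\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist{leftmargin=2.4em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\sB}{\mathscr B}
\newcommand{\sP}{\mathscr P}
\newcommand{\sS}{\mathscr S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
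\DeclareMathOperator{\tr}{tr}

\title[Eventual regularity in a thermal bath]
{Eventual regularity for the Boltzmann and Landau equations in a thermal bath}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional large-data regularity theorem for the equation
\[
 \partial_tf+v\cdot\nabla_xf=\kappa Q(f)
 +\sigma\dv_v\bigl(\jv^s(\nabla_vf+vf)\bigr)
 \qquad\text{on }\T^3\times\R^3,
\]
where $Q$ is the Landau--Coulomb operator ($0<s\leqslant2$) or the hard-sphere
Boltzmann operator ($1\leqslant s\leqslant2$). The constant $\kappa$ may be
arbitrarily large and $\sigma>0$ arbitrarily small. Every probability density
with finite energy and entropy is the initial value of a global renormalized
solution that is $C^\infty$ after a finite time and converges exponentially to
the Maxwellian. This time does not depend on the initial datum. We assume no
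symmetry and no bound on the hydrodynamic fields. The key tool is a Krylov-type
estimate in which the conservation laws replace the upper bound on the
coefficients. It allows a De Giorgi iteration in which the quadratic part of the
collision operator is never estimated. To our knowledge, this is the first
analogue of Leray's eventual regularity theorem for these collision operators in
three space dimensions.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Two theories describe large solutions of the spatially inhomogeneous Boltzmann
and Landau equations. The first, due to DiPerna and Lions \cite{DL88,DL89} and
extended to long-range interactions in \cite{Lions94,Villani96,AV02}, produces
global renormalized solutions from any datum with finite mass, energy and entropy.
These solutions lie in $L\log L$, which is too little to define the collision
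operator as a distribution. The second is the regularity theory of linear kinetic
equations with rough coefficients. In divergence form, Harnack and H\"older
estimates were proved by Golse, Imbert, Mouhot and Vasseur \cite{GIMV19}. In
nondivergence form they were obtained recently by Hao and Zhang \cite{HZ26}, whose
starting point is a Krylov-type estimate, that is, a space--time $L^p$ bound with
$p>1$ for the density of a kinetic It\^o process; see also \cite{LMM26,LMMNSZ26}.

\vspace{1mm}

All these linear estimates require bounded coefficients. In the nonlinear
equations the coefficients are velocity averages of the unknown, and no such bound
is available. The resulting regularity theorems are therefore conditional:
solutions remain smooth as long as the hydrodynamic fields, or some stronger norms,
remain bounded \cite{HS20,IS22,GHS26}. Another conditional criterion, for the
Boltzmann equation, is given in \cite{HJKLP26}.

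\vspace{1mm}

For the Navier--Stokes equations, the weak and strong theories are linked by a
theorem of Leray \cite{Leray34}: his global weak solutions are smooth after a finite
time. For the spatially homogeneous Landau--Coulomb equation, partial and eventual
regularity were proved in \cite{GGIV22,DHJ24}, before blow-up was ruled out in
\cite{GS25}. In the inhomogeneous case, smooth solutions exist near equilibrium
\cite{Ukai74,Guo02}. Large amplitudes are allowed when the relative entropy is small
\cite{DHWY17}, but the threshold then depends on a weighted supremum norm of the
datum, so such a result cannot be applied to a weak solution at a late time.
Unconditional bounds are known in one space dimension \cite{Zhu26} and for the
Landau--Fermi--Dirac equation \cite{GH26}, where the Pauli principle bounds $f$.
On the negative side, singularities form for very hard potentials
\cite{BCGJVY26}, and nonuniqueness of renormalized solutions for hard spheres has
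been announced in \cite{OpenAI26}.

\vspace{1mm}

Here we consider a gas or plasma in contact with a thermal bath, which is modelled
by a linear Fokker--Planck term. Renormalized solutions were first introduced for
an equation of this kind \cite{DL88}. The bath is linear and acts only on the
velocity, so it is negligible compared with the collisions wherever the density
$\rho=\int f\dd v$ is large. Two difficulties therefore remain. The collision
operator is quadratic and local in $x$, while $\rho^2$ is not known to be
integrable, so it cannot be treated as a source. Nor can it be placed in the
principal part, since the hypoelliptic estimates above degenerate with the size of
the coefficients.

\vspace{1mm}

We show that both difficulties can be avoided by using the conservation laws, and
we obtain Leray's theorem in three space dimensions for an arbitrarily weak bath.

\subsection{Main results}

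Let $\T^3=\R^3/\mathbb Z^3$ and $\jv=(1+|v|^2)^{1/2}$. The unknown
$f(t,x,v)\geqslant0$ is defined on $[0,\infty)\times\T^3\times\R^3$ and solves
\begin{equation}\label{eq:main}
 \partial_tf+v\cdot\nabla_xf=\kappa Q(f)+\sB f,
 \qquad
 \sB f:=\sigma\dv_v\bigl(\jv^s(\nabla_vf+vf)\bigr).
\end{equation}
With $z=v-v_*$, the operator $Q$ is one of the following.
\begin{itemize}
\item[(B)] The Boltzmann operator for hard spheres:
\[
 Q(f)=\frac1{4\pi}\int_{\R^3}\!\int_{\mathbb S^2}|z|\,(f'f'_*-ff_*)\dd\omega\dd v_*,
 \qquad v',v_*'=\frac{v+v_*}2\pm\frac{|z|}2\,\omega .
\]
\item[(L)] The Landau operator for the Coulomb interaction:
\[
 Q(f)=\dv_v\int_{\R^3}a(z)\,(f_*\nabla f-f\nabla f_*)\dd v_*,
 \qquad a(z)=\frac{|z|^2I_3-z\otimes z}{|z|^3}.
\]
\end{itemize}
The parameters $\Theta:=(\kappa,\sigma,s)$ satisfy
\begin{equation}\label{eq:param}
 \kappa\geqslant0,\qquad\sigma>0,\qquad
 1\leqslant s\leqslant2\ \text{ in case (B)},\qquad
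 0<s\leqslant2\ \text{ in case (L)}.
\end{equation}
The value $s=1$ is the growth of the collision frequency with a background of hard
spheres. We normalize the total mass to one, which only changes $\kappa$, and set
\[
 \mu(v):=(2\pi)^{-3/2}\e^{-|v|^2/2},
 \qquad
 H(f):=\int_{\T^3\times\R^3}f\log\frac f\mu\dd x\dd v .
\]
Renormalized solutions are understood with a defect measure, as in
\cite{Villani96,AV02}; see Definition~\ref{def:renorm}.

\begin{theorem}\label{main}
Assume \eqref{eq:param}. There are positive constants
\[
 C_0=C_0(\sigma,s),\qquad\lambda=\lambda(\sigma,s),\qquad T_*=T_*(\Theta)
\]
such that every probability density $f_0$ with $H(f_0)<\infty$ is the initial value
of a global renormalized solution $f$ of \eqref{eq:main} with these properties.
\begin{itemize}
\item[(i)] (Krylov-type estimate and entropy decay) For almost every $t\geqslant0$,
\[
 \|f\|_{L^{17/15}((t,t+1)\times\T^3\times\R^3)}
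 +\|\rho\|_{L^{7/6}((t,t+1)\times\T^3)}\leqslant C_0\bigl(1+H(f_0)\bigr),
\]
and $H(f(t))\leqslant C_0\e^{-\lambda t}H(f_0)$.
\item[(ii)] (Eventual regularity) On $[T_*,\infty)\times\T^3\times\R^3$, the function
$f$ is a $C^\infty$ solution of \eqref{eq:main}, and
\[
 f(t,x,v)\leqslant2\exp\bigl(-\jv^{s/8}\bigr).
\]
\item[(iii)] (Smooth relaxation) For all integers $k,m\geqslant0$ and all
$t\geqslant T_*$,
\[
 \sup_{x,v}\,\jv^k\bigl|\nabla^m_{t,x,v}(f-\mu)(t,x,v)\bigr|
 \leqslant C(\Theta,k,m)\,\e^{-\lambda t/4}.
\]
\end{itemize}
Moreover, for each $\tau>0$ there is $\varepsilon=\varepsilon(\Theta,\tau)>0$ such that
{\rm(ii)} holds with $\tau$ in place of $T_*$ whenever $H(f_0)\leqslant\varepsilon$.
\end{theorem}

The conclusions hold for every limit of the DiPerna--Lions type approximation in
Section~\ref{sec:existence}. The constants $C_0$, $\lambda$, $T_*$ and $\varepsilon$
are effective, and those in (i) are independent of the Knudsen number $1/\kappa$.

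\begin{remark}\label{rem:limits}
The theorem does not settle the problem without a bath. Our constants degenerate as
$\sigma\to0$, and the proof uses $s>0$ to control large velocities. We also make no
claim of regularity or uniqueness on $(0,T_*)$.
\end{remark}

The proof rests on a counterpart of the density estimate of Hao and Zhang \cite{HZ26}
that needs no upper bound on the coefficients (Theorem~\ref{thm:krylov}). It says that
a density belongs to $L^{17/15}$ if its Fisher information in $v$ is finite and its
mass and momentum balances have integrable sources. The Fisher information keeps
the gas from being cold, and Serre's compensated integrability \cite{Serre18,Serre19}
keeps a gas with positive pressure from staying concentrated in $x$. Collisions do not
appear in either hypothesis.

\vspace{1mm}

We apply this estimate to the excess of $f$ over a multiple of the barrier
$M=\exp(-\jv^{s/8})$. Collisions between two particles of the excess cannot increase
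any nonnegative collision invariant carried by the excess. All other collisions
contribute at most linearly (Lemma~\ref{lem:invariants}). Since $v_i$ is a difference
of two nonnegative collision invariants, these one-sided bounds control the momentum
source of the excess in $L^1$.

\vspace{1mm}

The Fisher information at high levels comes from a truncated $H$-theorem whose error
is again linear (Lemma~\ref{lem:truncatedH}). Truncated entropies were used for
spatially homogeneous equations in \cite{GGIV22,GIS23}, and our computation in case (L)
adapts the one in \cite{GGIV22}. The comparison with a barrier in case (B) is in the
spirit of \cite{GPV09}. A De Giorgi iteration then shows that small entropy alone
implies a pointwise bound (Theorem~\ref{thm:eps}).

\vspace{1mm}

Finally, the entropy does become small. We prove this by the hypocoercive method of
\cite{DMS15}, with the Poisson equation replaced by a Monge--Amp\`ere equation. An
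optimal transport corrector of this kind was used for the linear Langevin equation by
Lu \cite{Lu26}.

\subsection{Organization of the paper}

Section~\ref{sec:krylov} contains the Krylov-type estimate. In
Section~\ref{sec:existence} we construct renormalized solutions and estimate their
entropy. Section~\ref{sec:degiorgi} derives pointwise bounds from small entropy, and
Section~\ref{sec:proof} completes the proof of Theorem~\ref{main}. Three auxiliary
arguments of a standard nature are given in the appendix.

\subsection{Notation}

Unlabelled gradients and divergences are taken in $v$. Subscripts $*$ and primes
indicate evaluation at $v_*$, $v'$ and $v_*'$. We put
\[
 Y:=\partial_t+v\cdot\nabla_x,\qquad p:=\tfrac{17}{15}.
\]
For symmetric matrices, $A:B=\tr(AB)$, and $A\preceq B$ means that $B-A$ is positive
semidefinite. A \emph{collision invariant} is a linear combination of
$1,v_1,v_2,v_3,|v|^2$. Unless specified otherwise, the letters $C$ and $c$ stand for
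positive constants that depend only on $\Theta$.

Let $\cL g=\dv(A\nabla g-Bg)$, where $A$ is symmetric and $A,B$ are smooth in $v$. Let
$G(v)>0$ be smooth, $h=f/G$, and $\beta\in C^{1,1}_{\rm loc}$. The chain rule gives
\begin{equation}\label{eq:kato}
 \beta'(h)\,\cL f=\cL\bigl(G\beta(h)\bigr)
 +\bigl(h\beta'(h)-\beta(h)\bigr)\cL G-G\beta''(h)\,A\nabla h\cdot\nabla h .
\end{equation}
This holds in the weak sense when $f\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$.

\section{A Krylov-type estimate from conservation laws}\label{sec:krylov}

No equation is involved in this section. For a function $g(t,x,v)\geqslant0$ and a
polynomial $\psi(v)$, write
\[
 Z_\psi[g]:=\partial_t\int\psi g\dd v+\dv_x\int v\,\psi g\dd v,
 \qquad
 S[g]:=\int(1,v)\otimes(1,v)\,g\dd v,
\]
and
\[
 \cN(g):=\|\jv^2g\|_{L^1}+\|Z_1[g]\|_{L^1}+\sum_{i=1}^3\|Z_{v_i}[g]\|_{L^1}.
\]
The row-wise divergence of the $4\times4$ matrix $S[g]$ in $(t,x)$ has components
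$Z_1[g]$ and $Z_{v_i}[g]$. We use the following inequality, which Serre himself applied
to the moments of a solution of the Boltzmann equation.

\begin{theorem}[Serre \cite{Serre18,Serre19}]\label{thm:serre}
Let $S$ be an integrable, compactly supported field of symmetric positive semidefinite
$4\times4$ matrices on $\R^4$ such that $\Div S\in L^1$. Then
\[
 \int_{\R^4}(\det S)^{1/3}\leqslant C\,\|\Div S\|_{L^1}^{4/3}
\]
with an absolute constant $C$.
\end{theorem}

\begin{theorem}[Krylov-type estimate]\label{thm:krylov}
Let $g\geqslant0$ be defined on $\R\times\T^3\times\R^3$, with compact support in $t$ and
$\cN(g)<\infty$. If $\varphi^2\leqslant g$ and $\nabla_v\varphi\in L^2$, then
\begin{equation}\label{eq:krylov}
 \|\varphi^2\|_{L^{p}_{t,x,v}}+\Bigl\|\int\varphi^2\dd v\Bigr\|_{L^{7/6}_{t,x}}
 \leqslant C\bigl(\cN(g)+\|\nabla_v\varphi\|_{L^2}^2\bigr)
\end{equation}
with an absolute constant $C$.
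\end{theorem}

\begin{proof}
Put $X:=\cN(g)+\|\nabla_v\varphi\|_{L^2}^2$, $F:=\varphi^2$ and $\varrho:=\int F\dd v$.
Extend $g$ periodically and multiply $S[g]$ by a fixed nonnegative cutoff in $x$ that
equals one on the unit cube. Since $0\preceq S[F]\preceq S[g]$, Theorem~\ref{thm:serre}
and Sobolev's inequality in $v$ give
\begin{equation}\label{eq:two}
 \iint(\det S[F])^{1/3}\dd x\dd t\leqslant CX^{4/3},
 \qquad
 \iint\|F\|_{L^3_v}\dd x\dd t\leqslant CX .
\end{equation}
Fix $(t,x)$ with $\varrho>0$, and let $u$ and $\Sigma$ be the mean and the covariance of
the probability density $F/\varrho$. Then $\det S[F]=\varrho^4\det\Sigma$. By Chebyshev's
inequality, the ellipsoid $E=\{v:(v-u)\cdot\Sigma^{-1}(v-u)\leqslant6\}$ carries at least
half of the mass. Hence
\[
 \tfrac12\varrho\leqslant\|F\|_{L^3_v}|E|^{2/3}=C\|F\|_{L^3_v}(\det\Sigma)^{1/3},
 \qquad\text{so that}\qquad
 \varrho^{7/3}\leqslant C\|F\|_{L^3_v}(\det S[F])^{1/3}.
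\]
The Cauchy--Schwarz inequality and \eqref{eq:two} yield
$\iint\varrho^{7/6}\leqslant CX^{7/6}$. Finally,
$\int F^{17/15}\dd v\leqslant\varrho^{14/15}\|F\|_{L^3_v}^{1/5}$, and so
\[
 \iiint F^{17/15}\leqslant\Bigl(\iint\varrho^{7/6}\Bigr)^{4/5}
 \Bigl(\iint\|F\|_{L^3_v}\Bigr)^{1/5}\leqslant CX^{17/15}.\qedhere
\]
\end{proof}

\section{Existence and relaxation of weak solutions}\label{sec:existence}

\subsection{Regularized equations}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$. For $n\geqslant1$ put $\chi_n:=\chi\bigl((|v|^2+|v_*|^2)/n^2\bigr)$.

In case (B), we define $Q_n(f)=Q_n^+(f,f)-f\nu_n[f]$ by replacing the kernel $|z|$ with
$\chi_n|z|$. In case (L), we put
\[
 a_n:=\frac{|z|^2I_3-z\otimes z}{(|z|^2+n^{-2})^{3/2}},\qquad
 b_n:=\dv a_n=\frac{-2z}{(|z|^2+n^{-2})^{3/2}},\qquad
 c_n:=-\dv b_n=\frac{6n^{-2}}{(|z|^2+n^{-2})^{5/2}},
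\]
so that $\int c_n=8\pi$. With $K_n:=\chi_na_n$, we define $Q_n(f):=Q_n(f,f)$, where
\[
 Q_n(F,g):=\dv_v\int\bigl(K_n\nabla g+g\,\dv_{v_*}K_n\bigr)F_*\dd v_* .
\]
For $F\geqslant0$, the operator $Q_n(F,\cdot)$ has the form $\cL$ with $A\succeq0$. Since
$a_n(\nabla_v-\nabla_{v_*})\chi_n=0$, we have
\begin{equation}\label{eq:weakL}
 \int\psi\,Q_n(F,g)\dd v
 =\iint gF_*\,\chi_n\bigl(a_n:\nabla^2\psi+2b_n\cdot\nabla\psi\bigr)\dd v\dd v_* .
\end{equation}
Let $k_n:=c_n+|z|^{-1}+|z|^{-2}$. Uniformly in $n$,
\begin{equation}\label{eq:kn}
\begin{gathered}
 |K_n|+|\dv_vK_n|+|\dv_{v_*}K_n|+|\dv_v\dv_{v_*}K_n|\leqslant Ck_n,\\
 \|k_n*F\|_{L^\infty}\leqslant C\bigl(\|F\|_{L^1}+\|F\|_{L^\infty}\bigr).
\end{gathered}
\end{equation}
In both cases the usual symmetrization shows that $\int\psi\,Q_n(f)\dd v=0$ for every
collision invariant $\psi$, and that $\int Q_n(f)\log f\dd v\leqslant0$. We introduce the
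Fisher information
\[
 \iota:=\int\jv^s\,\frac{|\nabla f+vf|^2}{f}\dd v,\qquad I:=\int_{\T^3}\iota\dd x .
\]

\begin{definition}\label{def:reg}
A \emph{regularized solution} is a curve of probability densities
$f\in C([0,\infty);L^1)$ that solves, for some $n$,
\begin{equation}\label{eq:reg}
 Yf=\kappa\vartheta\,Q_n(f)+\sB f,\qquad\vartheta:=(1+\rho/n)^{-1},
\end{equation}
in the sense of distributions, and such that on bounded time intervals $f/\mu$ and
$\mu/f$ are bounded and $I$ is integrable.
\end{definition}

Such solutions exist by Lemma~\ref{lem:approx}. They satisfy
$f\in L^2_{t,x}H^1_v$ and $Yf\in L^2_{t,x}H^{-1}_v$ locally. Mollification in $(t,x)$
commutes with $Y$, so the chain rule $Y(G\beta(f/G))=\beta'(f/G)\,Yf$ is valid. The
Gaussian bounds allow us to remove cutoffs in $v$. In particular, writing
$H(t)=H(f(t))$,
\begin{equation}\label{eq:H}
 H(t_2)+\sigma\int_{t_1}^{t_2}I\dd t\leqslant H(t_1),\qquad t_1\leqslant t_2 .
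\end{equation}
No estimate below depends on $n$ or on the qualitative bounds in
Definition~\ref{def:reg}.

\subsection{Entropy estimates}

In this subsection the constants depend only on $(\sigma,s)$. With $j=\int vf\dd v$ and
$P=\int v\otimes vf\dd v$, a regularized solution satisfies
\begin{equation}\label{eq:moments}
 \partial_t\rho+\dv_xj=0,\qquad
 \partial_tj+\dv_xP=\Xi:=-\sigma\int\jv^s(\nabla f+vf)\dd v .
\end{equation}
Integration by parts and the Cauchy--Schwarz inequality give
\[
 \int\bigl(\jv^{2+s}-6\jv^s\bigr)f\dd v\leqslant\int\jv^sv\cdot(\nabla f+vf)\dd v
 \leqslant\Bigl(\iota\int\jv^{2+s}f\dd v\Bigr)^{1/2}.
\]
As $s\leqslant2$, it follows that
\begin{equation}\label{eq:fisher}
 \int\bigl(\jv^{2+s}f+|\nabla\sqrt f|^2\bigr)\dd v\leqslant C(\rho+\iota),
 \qquad|\Xi|\leqslant C\bigl(\sqrt{\rho\iota}+\iota\bigr).
\end{equation}
We also recall the classical bound $\iint(\jv^2+|\log f|)f\leqslant C(1+H(f))$.

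\begin{proposition}\label{prop:down}
Every regularized solution satisfies, for all $t\geqslant0$,
\begin{equation}\label{eq:global-krylov}
 \|f\|_{L^p((t,t+1)\times\T^3\times\R^3)}+\|\rho\|_{L^{7/6}((t,t+1)\times\T^3)}
 \leqslant C\bigl(1+H(t)\bigr).
\end{equation}
Moreover $H(1)\leqslant C$, whatever the initial datum.
\end{proposition}

\begin{proof}
Let $\zeta\in C_c^\infty((t,t+1))$ with $0\leqslant\zeta\leqslant1$ and
$\int|\zeta'|\leqslant2$. By \eqref{eq:H}--\eqref{eq:fisher}, both $\cN(\zeta f)$ and
$\|\nabla\sqrt{\zeta f}\|_{L^2}^2$ are at most $C(1+H(t))$. Apply
Theorem~\ref{thm:krylov} with $\varphi^2=g=\zeta f$, and let $\zeta\uparrow1$. This proves
\eqref{eq:global-krylov}.

Set $W(t):=\iint\jv^{2+s}f+\|f(t)\|_{L^p}\geqslant1$ and $\theta:=2/(2+s)<1$. Jensen's
inequality gives $\iint f\log f\leqslant\frac p{p-1}\log W$ and
$\iint\jv^2f\leqslant W^\theta$, so $H\leqslant CW^\theta$. For $t\leqslant1$ we have
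$\int_t^{2t}W\leqslant C(1+H(t))$. Since $H$ is nonincreasing,
\[
 1+H(2t)\leqslant Ct^{-1}\bigl(1+H(t)\bigr)^\theta .
\]
Iterating over $t=2^{-k}$, $k=1,\dots,m$, we get
$1+H(1)\leqslant(1+H(0))^{\theta^m}\prod_{k=1}^m(C2^k)^{\theta^{k-1}}$. It remains to let
$m\to\infty$.
\end{proof}

We need two facts from optimal transport. First, if $\rho$ is a smooth positive
probability density on $\T^3$, there is a unique smooth periodic function $\phi$ of mean
zero such that
\begin{equation}\label{eq:MA}
 D:=I_3+\nabla_x^2\phi\succ0,\qquad\det D=\rho,
\end{equation}
and $x+\nabla_x\phi$ is the optimal map from $\rho$ to Lebesgue measure
\cite{Caffarelli92,Cordero99}. Second, Talagrand's inequality holds on $\T^3$
\cite{OV00}. Together they give
\begin{equation}\label{eq:talagrand}
 |\nabla_x\phi|\leqslant1,\qquad
 \int\rho\,|\nabla_x\phi|^2\dd x\leqslant C\int\rho\log\rho\dd x .
\end{equation}

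\begin{proposition}\label{prop:decay}
There is $\lambda=\lambda(\sigma,s)>0$ such that every regularized solution satisfies
$H(t)\leqslant\e^{1-\lambda t}H(0)$ for all $t\geqslant0$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Consider first a positive function $f$ that is smooth in $(t,x)$ and
satisfies \eqref{eq:moments}. Write $j=\rho u$ and $P=\rho(\Sigma+u\otimes u)$. Split
$H=H_1+H_2$, where $H_1=\int\rho\log\rho$ and $H_2=\iint f\log(f/\rho\mu)$. Gaussians
minimize the entropy at given mean and covariance. Together with the Gaussian
logarithmic Sobolev inequality, this gives
\begin{equation}\label{eq:H2}
 \int\rho\,\bigl(|u|^2+\tr\Sigma-3-\log\det\Sigma\bigr)\dd x\leqslant2H_2\leqslant I .
\end{equation}
Let $\phi(t)$ solve \eqref{eq:MA}. It is smooth in $t$ by the implicit function theorem.
Put $X:=\int j\cdot\nabla_x\phi\dd x$. Then $|X|\leqslant CH$ by \eqref{eq:talagrand}
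and \eqref{eq:H2}.

The cofactor matrix $\rho D^{-1}$ is divergence free, so differentiating \eqref{eq:MA}
gives $\dv_x(\rho D^{-1}\nabla_x\dot\phi)=-\dv_xj$. Testing with $\dot\phi$ and using the
Cauchy--Schwarz inequality, we find
\[
 -\int j\cdot\nabla_x\dot\phi=\int\rho\,D^{-1}\nabla_x\dot\phi\cdot\nabla_x\dot\phi
 \leqslant\int\rho\,Du\cdot u .
\]
Therefore
\[
 X'=\int P:(D-I_3)+\int\Xi\cdot\nabla_x\phi+\int j\cdot\nabla_x\dot\phi
 \geqslant\int\rho\,\bigl(\Sigma:D-\tr\Sigma-|u|^2\bigr)+\int\Xi\cdot\nabla_x\phi .
\]
We have $\Sigma:D\geqslant3+\log\det\Sigma+\log\rho$, so the first integral on the right
is at least $H_1-I$. By \eqref{eq:fisher} and \eqref{eq:talagrand}, the second is at least
$-\frac12H_1-CI$. Thus
\begin{equation}\label{eq:corrector}
 X'\geqslant\tfrac12H-CI .
\end{equation}

\textit{Step 2.} Let $f$ be a regularized solution. Mollify it in $(t,x)$ with a kernel
that averages over later times only. This preserves the linear relations
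\eqref{eq:moments}. By convexity and \eqref{eq:H}, it does not increase $H(t)$ or
$\int_t^\infty I$. We integrate \eqref{eq:corrector} and remove the mollification by
Fatou's lemma, obtaining
\[
 E(t):=\int_t^\infty H\leqslant\lambda^{-1}H(t)\qquad(t\geqslant0)
\]
for some $\lambda>0$. Hence $E'\leqslant-\lambda E$, and
$H(t+\lambda^{-1})\leqslant\lambda E(t)\leqslant\e^{-\lambda t}H(0)$.
\end{proof}

\subsection{Renormalized solutions}

Let $b:=f/(1+f)$. Formula \eqref{eq:kato} with $G=1$ reads
\begin{equation}\label{eq:renormL}
 \frac{\cL f}{(1+f)^2}=\nabla^2:(Ab)-\dv\bigl((\dv A+B)b\bigr)+b^2\dv B
 +\frac{2A\nabla f\cdot\nabla f}{(1+f)^3}.
\end{equation}
We take this as the definition of the left side for $\sB$ and for the Landau operator.
For the latter, $A=a*f$, $B=\dv A$ and $\dv B=-8\pi f$.

\begin{definition}\label{def:renorm}
A function $f\geqslant0$ is a \emph{renormalized solution} of \eqref{eq:main} with
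initial value $f_0$ if $f(t)$ has unit mass and $H(f(t))\leqslant H(f_0)$ for almost
every $t$, if $\nabla_v\sqrt f\in L^2_{\rm loc}$, and if
\[
 Yb\geqslant(1+f)^{-2}\bigl(\kappa Q(f)+\sB f\bigr),\qquad b|_{t=0}=f_0/(1+f_0),
\]
holds weakly against nonnegative test functions in
$C_c^\infty([0,\infty)\times\T^3\times\R^3)$.
\end{definition}

Given a probability density $f_0$ with $H(f_0)<\infty$, truncate $f_0/\mu$ to the interval
$[1/n,n]$ and normalize the mass. The resulting densities $f_0^n$ satisfy $f_0^n\to f_0$
in $L^1$ and $H(f_0^n)\to H(f_0)$. Let $f_n$ be a regularized solution with index $n$
and initial value $f_0^n$.

\begin{proposition}\label{prop:limit}
A subsequence of $(f_n)$ converges almost everywhere and in
$L^1((0,T)\times\T^3\times\R^3)$ for every $T$. Any such limit is a renormalized solution
with initial value $f_0$.
\end{proposition}

\begin{proof}
We follow \cite{DL88,Villani96}. Let $A_n,B_n$ be the coefficients of the differential
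part of the right side of \eqref{eq:reg}, and put $b^n=f_n/(1+f_n)$. Then
\[
 Yb^n=\dv(A_n\nabla b^n-B_nb^n)+P_n+F_n,
\]
where
\[
 P_n=\frac{2A_n\nabla f_n\cdot\nabla f_n}{(1+f_n)^3}
 +\frac{\kappa\vartheta Q_n^+(f_n,f_n)}{(1+f_n)^2},
 \qquad
 F_n=(b^n)^2\dv B_n-\frac{\kappa\vartheta f_n\nu_n[f_n]}{(1+f_n)^2},
\]
and the last term in each expression is absent in case (L). By \eqref{eq:kn} and the
bounds on mass and energy, $A_n$, $B_n$ and $F_n$ are bounded in $L^1_{\rm loc}$. Also
$P_n\geqslant2A_n\nabla b^n\cdot\nabla b^n$. Testing with the square of a cutoff and
using Young's inequality shows that $P_n$, and hence $A_n\nabla b^n$, is bounded in
$L^1_{\rm loc}$. By \eqref{eq:fisher}, $|\nabla b^n|\leqslant|\nabla\sqrt{f_n}|$ is
bounded in $L^2_{\rm loc}$. Lemma~\ref{lem:compact} gives a subsequence that converges
almost everywhere. The entropy and energy bounds upgrade this to $f_n\to f$ in $L^1$.

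Along a further subsequence, $\vartheta\to1$ almost everywhere, and $A_n$, $\dv A_n$,
$B_n$, $\dv B_n$, $\nu_n[f_n]$ converge in $L^1_{\rm loc}$ and almost everywhere to the
coefficients associated with $f$. Since $0\leqslant b^n\leqslant1$, all terms other than
$P_n$ pass to the limit in the form \eqref{eq:renormL}. The gain term is handled by
Fatou's lemma. The other part of $P_n$ equals $8A_n\nabla y_n\cdot\nabla y_n$ with
$y_n=(1+f_n)^{-1/2}$. Here $\nabla y_n$ converges weakly in $L^2_{\rm loc}$, so this term
is lower semicontinuous by Egorov's theorem.
\end{proof}

\section{Pointwise bounds from small entropy}\label{sec:degiorgi}

Define
\[
 \alpha:=s/8,\qquad M(v):=\exp\bigl(-\jv^\alpha\bigr).
\]
Then $M\leqslant\e^{-1}$ and $|\nabla M|+|\nabla^2M|\leqslant CM$. Since
$\nabla M=-\alpha\jv^{\alpha-2}vM$, we also have
\begin{equation}\label{eq:BM}
 \sB M=\sigma\dv\bigl(\jv^s(1-\alpha\jv^{\alpha-2})\,vM\bigr)
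 \leqslant\bigl(C\jv^s-c\jv^{s+\alpha}\bigr)M .
\end{equation}
For $1\leqslant\Lambda<\Lambda'\leqslant2$ we use the notation
\begin{equation}\label{eq:excess}
 \delta:=\Lambda'-\Lambda,\qquad h:=\frac fM,\qquad
 \beta(h):=\frac1\delta\int_\Lambda^{\Lambda'}(h-\ell)_+\dd\ell,\qquad g:=M\beta(h),
\end{equation}
and
\[
 w:=h\beta'(h)-\beta(h)=\frac1\delta\int_\Lambda^{\Lambda'}\ell\,\1_{\{h>\ell\}}\dd\ell,
 \qquad
 \cR:=\int_{\{h>\Lambda\}}\jv^2f\dd v .
\]
We call $g$ the \emph{excess}. Directly from the definitions,
\begin{equation}\label{eq:elementary}
 (f-\Lambda'M)_+\leqslant g\leqslant f\1_{\{h>\Lambda\}},\qquad
 0\leqslant f-g\leqslant2M,\qquad
 0\leqslant w\leqslant2,\qquad
 wM\leqslant f\1_{\{h>\Lambda\}} .
\end{equation}

\subsection{Collisions above a barrier}

In the next two lemmas, $f\in H^1_{\rm loc}(\R^3)$ is a function of $v$ alone, lying
between two positive multiples of $\mu$. The point of both lemmas is that the right-hand
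sides are linear in $f$.

\begin{lemma}[Collision invariants of the excess]\label{lem:invariants}
Let $\psi$ be one of the five positive collision invariants $1$, $\jv^2$, $\jv^2+v_i$.
Then
\[
 \int\psi\,\beta'(h)\,Q_n(f)\dd v\leqslant C\cR+C\int\psi\,w\,\jv^sM\dd v .
\]
\end{lemma}

\begin{proof}
\textit{Case (B).} Fix $\ell\in[\Lambda,\Lambda']$ and let
$\eta:=\psi\1_{\{h>\ell\}}$. Then
\[
 \int\eta\,Q_n(f)\dd v=\frac1{8\pi}\iiint\chi_n|z|\,ff_*\,
 (\eta'+\eta'_*-\eta-\eta_*)\dd\omega\dd v_*\dd v,
\]
and $\eta'+\eta_*'\leqslant\psi+\psi_*$. We split the domain into three parts.

Where $h>\ell$ and $h_*>\ell$, the integrand is nonpositive.

Where $h>\ell\geqslant h_*$, the bracket is at most $\psi_*$ and $f_*\leqslant2M_*$. This
region and its mirror image contribute at most
$C\int_{\{h>\ell\}}\jv f\dd v\leqslant C\cR$.

Where $h\leqslant\ell$ and $h_*\leqslant\ell$, we have $ff_*\leqslant\ell^2MM_*$. By
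Lemma~\ref{lem:gain}, this region contributes at most
\[
 \ell^2\int\eta\,Q^+(M,M)\dd v\leqslant C\int\psi\,\ell\,\1_{\{h>\ell\}}\jv M\dd v .
\]
It remains to average over $\ell$ and to recall that $s\geqslant1$.

\smallskip
\textit{Case (L).} Apply \eqref{eq:kato} with $\cL=Q_n(f,\cdot)$ and $G=M$, and drop the
last term. Since $\int\psi\,Q_n(g,g)\dd v=0$, we obtain
\[
 \int\psi\beta'(h)Q_n(f)\leqslant\int\psi\,Q_n(f-g,g)
 +\int\psi w\,Q_n(g,M)+\int\psi w\,Q_n(f-g,M).
\]
By \eqref{eq:weakL}, \eqref{eq:kn} and \eqref{eq:elementary}, the first term is at most
$C\int\jv g$. For $F\geqslant0$, \eqref{eq:kn} gives $|Q_n(F,M)|\leqslant CM\,(k_n*F)$.
So the second term is at most $C\int g\,\bigl(k_n*(\psi M)\bigr)\leqslant C\int g$, and
the third is at most $C\int\psi wM$. Each of the three is bounded by $C\cR$.
\end{proof}

To truncate the $H$-theorem we need a barrier whose logarithm is a collision invariant.
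We use
\[
 G_R(v):=2\exp\bigl(-|v|^2/(2R^2)\bigr),\qquad R\geqslant2 .
\]

\begin{lemma}[Truncated $H$-theorem]\label{lem:truncatedH}
With $q:=f/G_R$,
\[
 \int Q_n(f)\log_+q\dd v\leqslant CR^4\int\jv\,(f-G_R)_+\dd v .
\]
\end{lemma}

\begin{proof}
Write $G=G_R$.

\textit{Case (B).} Let $\Pi:=(q\vee1)(q_*\vee1)$. Since $GG_*=G'G_*'$, symmetrization
gives
\[
 \int Q_n(f)\log_+q\dd v=\frac1{8\pi}\iiint_{\{\Pi>\Pi'\}}
 \chi_n|z|\,GG_*\,(q'q'_*-qq_*)\log\frac\Pi{\Pi'}\dd\omega\dd v_*\dd v .
\]
Where the integrand is positive, $qq_*<q'q_*'\leqslant\Pi'<\Pi$. Thus one of $q,q_*$ is
less than one, and $\Pi-1=(q-1)_++(q_*-1)_+$. At such points
\[
 (q'q'_*-qq_*)\log\frac\Pi{\Pi'}\leqslant\Pi'\log\frac\Pi{\Pi'}\leqslant\Pi-\Pi'
 \leqslant(q-1)_++(q_*-1)_+ .
\]
We conclude by $\int|z|\,G_*\dd v_*\leqslant CR^4\jv$.

\smallskip
\textit{Case (L).} Let $\xi:=\nabla\log(q\vee1)$ and $\eta:=\nabla\log(q\wedge1)$, so that
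$\xi\otimes\eta=0$ almost everywhere. Since $K_nz=0$,
\begin{align*}
 \int Q_n(f)\log_+q\dd v
 &=-\frac12\iint ff_*\,K_n(\xi-\xi_*+\eta-\eta_*)\cdot(\xi-\xi_*)
 \leqslant\iint ff_*\,K_n\xi\cdot\eta_*\\
 &=\iint GG_*\,K_n\nabla_v(q-1)_+\cdot\nabla_{v_*}(q_*\wedge1)\\
 &=\iint(q-1)_+\,(q_*\wedge1)\,\dv_v\dv_{v_*}(GG_*K_n).
\end{align*}
By \eqref{eq:kn}, the last factor is bounded in absolute value by
$C\jv\langle v_*\rangle GG_*k_n(z)$, and $k_n*(\jv G)\leqslant CR^4$.
\end{proof}

\subsection{Integrability of the excess}

Let $f$ be a regularized solution and fix $\tau\in(0,1]$. For the rest of this section,
constants may also depend on $\tau$. For $\Lambda\in[1,2]$ define
\[
 J_\Lambda:=\bigl((\Lambda-1)\tau,\,(4-\Lambda)\tau\bigr),\qquad
 U(\Lambda):=\int_{J_\Lambda}\iint_{\{f>\Lambda M\}}
 \bigl(\jv^2+\log_+f\bigr)f\dd x\dd v\dd t .
\]
With the notation \eqref{eq:excess}, choose $\zeta\in C_c^\infty(J_\Lambda)$ such that
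$0\leqslant\zeta\leqslant1$, $\zeta=1$ on $J_{\Lambda'}$, and
$|\zeta'|\leqslant2/(\tau\delta)$. On $J_1$, the function $f$ is bounded by a multiple of
$\mu$. Hence $g$ and $(f-G_R)_+$ have compact support in $v$, which justifies the
integrations by parts below.

\begin{lemma}[Balance laws]\label{lem:balance}
We have
\[
 \cN(\zeta g)+\iiint\zeta\,\bigl(\jv^{2+s}g+M\beta''(h)|\nabla h|^2\bigr)
 \leqslant C\delta^{-1}U(\Lambda).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be as in Lemma~\ref{lem:invariants}, and let $\sB^*$ be the formal adjoint of
$\sB$. By the chain rule and \eqref{eq:kato}, $Z_\psi[g]$ is the integrable function
\[
 Z_\psi[g]=\kappa\vartheta\int\psi\beta'(h)Q_n(f)+\int\psi w\,\sB M+\int g\,\sB^*\psi
 -\sigma\int\psi\jv^sM\beta''(h)|\nabla h|^2 .
\]
The function $C\jv^s-c\jv^{s+\alpha}$ is bounded above. Therefore
Lemma~\ref{lem:invariants}, \eqref{eq:BM} and \eqref{eq:elementary} show that the sum of
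the first two terms is at most $C\cR$. Moreover $\sB^*1=0$, and
$\sB^*\psi\leqslant C-\sigma\jv^{2+s}$ for the other four choices of $\psi$. Consequently
\begin{equation}\label{eq:onesided}
 Z_\psi[g]\leqslant C\cR,\qquad
 Z_{\jv^2}[g]+\sigma\int\bigl(\jv^{2+s}g+M\beta''(h)|\nabla h|^2\bigr)\dd v\leqslant C\cR .
\end{equation}
On the other hand, $\iint\zeta\cR\leqslant U(\Lambda)$ and
\begin{equation}\label{eq:mean}
 -\iint\zeta\,Z_\psi[g]=\iiint\zeta'\psi g\leqslant C\delta^{-1}U(\Lambda).
\end{equation}
Integrating the second inequality in \eqref{eq:onesided} against $\zeta$ gives the bound
for the triple integral in the statement. Next, write $|Z|=2Z_+-Z$. The first inequality
in \eqref{eq:onesided} and \eqref{eq:mean} then give
\[
 \iint\zeta\,|Z_\psi[g]|\leqslant C\delta^{-1}U(\Lambda).
\]
Since $v_i=(\jv^2+v_i)-\jv^2$, the same bound holds for $\psi=v_i$. Finally,
$Z_\psi[\zeta g]=\zeta Z_\psi[g]+\zeta'\int\psi g\dd v$, and the estimate for
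$\cN(\zeta g)$ follows.
\end{proof}

\begin{lemma}[Fisher information at high levels]\label{lem:high}
For every $R\geqslant2$,
\[
 \iiint\zeta\,|\nabla\sqrt f|^2\,\1_{\{f>2\}}
 \leqslant C\delta^{-1}R^4\bigl(U(\Lambda)+\e^{-R^\alpha/2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $q=f/G_R$ and $\Phi(q):=(q\log q-q+1)\1_{\{q>1\}}$. Then $\Phi'(q)=\log_+q$ and
$q\Phi'(q)-\Phi(q)=(q-1)_+$. Also
\[
 \sB G_R=\sigma(1-R^{-2})\dv(\jv^sv\,G_R)\leqslant C\jv^2G_R .
\]
Multiply \eqref{eq:reg} by $\zeta\Phi'(q)$ and integrate. By \eqref{eq:kato} and
Lemma~\ref{lem:truncatedH},
\[
 \sigma\iiint\zeta f\,|\nabla\log q|^2\,\1_{\{q>1\}}
 \leqslant\iiint|\zeta'|\,G_R\Phi(q)+CR^4\iiint\zeta\jv^2(f-G_R)_+ .
\]
We have $\{f>2\}\subset\{q>1\}$ and $|\nabla\log G_R|\leqslant|v|$. On $\{q>1\}$ we also
have $G_R\Phi(q)\leqslant f\log q\leqslant(\jv^2+\log_+f)f$. So the left side in the
statement is at most
\[
 C\delta^{-1}R^4\int_{J_\Lambda}\iint_{\{f>G_R\}}\bigl(\jv^2+\log_+f\bigr)f .
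\]
The part of this integral where $f>\Lambda M$ is at most $U(\Lambda)$. On the remaining
part, $G_R<f\leqslant2M<1$, which forces $|v|\geqslant R$. That part is therefore at most
$C\int_{\{|v|\geqslant R\}}\jv^2M\dd v\leqslant C\e^{-R^\alpha/2}$.
\end{proof}

\subsection{The iteration}

We now combine the last two lemmas with the Krylov-type estimate.

\begin{lemma}\label{lem:step}
There is $C_*=C_*(\Theta,\tau)$ such that, for $L\geqslant17$ and
$1\leqslant\Lambda<\Lambda'\leqslant2$,
\[
 U(\Lambda)\leqslant\e^{-L}\quad\Longrightarrow\quad
 U(\Lambda')\leqslant C_*\delta^{-3}L^{-8}\e^{-L}.
\]
\end{lemma}

\begin{proof}
Set $R:=(2L)^{1/\alpha}$, $r:=(L/17)^{1/\alpha}\geqslant1$, and
\[
 \varphi_1:=(\zeta\delta M/2)^{1/2}\,\beta'(h),\qquad
 \varphi_2:=\zeta^{1/2}\,(\sqrt f-\sqrt2)_+ .
\]
We have $\varphi_1^2\leqslant\zeta g$ because $\beta\geqslant\frac\delta2(\beta')^2$, and
$\varphi_2^2\leqslant\zeta(f-2)_+\leqslant\zeta g$ by \eqref{eq:elementary}. Since
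$\delta(\beta'')^2=\beta''$,
\[
 |\nabla\varphi_1|^2\leqslant\zeta M\beta''(h)|\nabla h|^2+C\zeta g .
\]
Theorem~\ref{thm:krylov} and Lemmas~\ref{lem:balance} and~\ref{lem:high} thus give
\begin{equation}\label{eq:phi}
 \|\varphi_1^2\|_{L^p}\leqslant C\delta^{-1}\e^{-L},\qquad
 \|\varphi_2^2\|_{L^p}\leqslant C\delta^{-1}R^4\e^{-L}.
\end{equation}
We divide the set $\{t\in J_{\Lambda'},\ f>\Lambda'M\}$ into three parts, and estimate
the contribution of each to $U(\Lambda')$.

\smallskip
\textit{High levels: $f>8$.} Here $f\leqslant4\varphi_2^2$. The term $f\log f$, together
with the part of $\jv^2f$ where $\jv\leqslant r$, contributes at most
\[
 Cr^2\|\varphi_2^2\|_{L^p}^p\leqslant C\delta^{-3}r^2R^5\e^{-17L/15}.
\]

\textit{Low levels and moderate velocities: $f\leqslant8$ and $\jv\leqslant r$.} Here the
integrand is at most $Cr^2$, while $\varphi_1^2\geqslant\frac\delta2\e^{-L/17}$. By
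\eqref{eq:phi} and Chebyshev's inequality, the contribution is at most
\[
 Cr^2\bigl(\delta^{-2}\e^{-16L/17}\bigr)^p\leqslant C\delta^{-3}r^2\e^{-16L/15}.
\]

\textit{Large velocities: $\jv>r$.} What has not yet been counted is at most $4\jv^2f$.
For $h>\Lambda'$ we have $\beta(h)=h-\Lambda'+\delta/2\geqslant\delta h/4$, that is,
$f\leqslant4g/\delta$. By Lemma~\ref{lem:balance}, the contribution is at most
\[
 16\,\delta^{-1}r^{-s}\iiint\zeta\jv^{2+s}g\leqslant C\delta^{-2}L^{-8}\e^{-L},
\]
because $s/\alpha=8$.

\smallskip
Since $r$ and $R$ are fixed powers of $L$ up to constants, the first two contributions
are also bounded by $C\delta^{-3}L^{-8}\e^{-L}$.
\end{proof}

\begin{theorem}[$\varepsilon$-regularity]\label{thm:eps}
For every $\tau\in(0,1]$ there is $\varepsilon_*=\varepsilon_*(\Theta,\tau)>0$ with the
following property. If a regularized solution satisfies $H(t_0)\leqslant\varepsilon_*$,
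then $f\leqslant2M$ almost everywhere on $\{t>t_0+\tau\}$.
\end{theorem}

\begin{proof}
Since $H$ is nonincreasing and the equation is autonomous, it suffices to take $t_0=0$
and to prove the bound on $J_2=(\tau,2\tau)$.

We have $\jv^\alpha\leqslant1+|v|^2/8$ and $(2\pi)^{3/2}\geqslant5\e$. On $\{f>M\}$ it
follows that
\[
 \log(f/\mu)-1\geqslant\log5-1+\tfrac38|v|^2\geqslant\tfrac38\jv^2 .
\]
Also $\log(f/\mu)-1\geqslant\log f$. Since $H$ is the integral of the nonnegative function
$f\log(f/\mu)-f+\mu$, we conclude that $U(1)\leqslant CH(0)$.

Choose $L_0\geqslant17$ with $8C_*L_0^{-2}\leqslant\e^{-1}$, and then $\varepsilon_*$ so
small that $U(1)\leqslant\e^{-L_0-1}$. Let $\Lambda_k:=2-1/k$, so that
$\Lambda_{k+1}-\Lambda_k\geqslant1/(2k^2)$. If $U(\Lambda_k)\leqslant\e^{-L_0-k}$, then
Lemma~\ref{lem:step} gives
\[
 U(\Lambda_{k+1})\leqslant8C_*k^6(L_0+k)^{-8}\e^{-L_0-k}\leqslant\e^{-L_0-k-1}.
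\]
By induction, $U(2)\leqslant U(\Lambda_k)\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ be a limit of the regularized solutions $f_n$, as in
Proposition~\ref{prop:limit}.

(i) Both estimates follow from Propositions~\ref{prop:down} and~\ref{prop:decay} and
Fatou's lemma.

(ii) By the same two propositions,
\begin{equation}\label{eq:universal}
 H(f_n(t))\leqslant C\e^{-\lambda t}\qquad(t\geqslant1),
\end{equation}
where $C$ is independent of $n$ and $f_0$. Choose $T_1=T_1(\Theta)\geqslant1$ with
$C\e^{-\lambda T_1}\leqslant\varepsilon_*(\Theta,1)$. Theorem~\ref{thm:eps} gives
$f_n\leqslant2M$ for $t>T_1+1$. On this set, dominated convergence allows us to pass to
the limit in the weak form of \eqref{eq:reg} itself. Hence $f\leqslant2M$ solves
\eqref{eq:main} there in the sense of distributions, and
$\nabla f=2\sqrt f\,\nabla\sqrt f\in L^2_{\rm loc}$. Lemma~\ref{lem:bootstrap} proves (ii)
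with $T_*:=T_1+2$.

If $\tau\leqslant1$ and $H(f_0)\leqslant\frac12\varepsilon_*(\Theta,\tau/2)$, then
$f_n\leqslant2M$ for $t>\tau/2$ and all large $n$. The same reasoning proves the last
statement of the theorem.

(iii) By \eqref{eq:universal} and the Csisz\'ar--Kullback--Pinsker inequality,
$\|f(t)-\mu\|_{L^1}\leqslant C\e^{-\lambda t/2}$. By Lemma~\ref{lem:bootstrap}, all
derivatives of $f-\mu$ are bounded with all polynomial weights, uniformly for
$t\geqslant T_*$. Interpolating on time intervals of unit length, we bound each weighted
derivative by a constant times the square root of the $L^1$ norm.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{The gain term of the barrier}

\begin{lemma}\label{lem:gain}
The hard-sphere gain term satisfies $Q^+(M,M)\leqslant C\jv M$.
\end{lemma}

\begin{proof}
Carleman's representation (see \cite{GPV09}) reads
\[
 Q^+(M,M)(v)=c\int_{\R^3}\frac{M(u)}{|v-u|}\int_{\{y\perp v-u\}}M(v+y)\dd y\dd u .
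\]
The two velocities $u$ and $v+y$ play symmetric roles, so we may restrict to
$|u|\leqslant|v+y|$ at the cost of a factor two. We have
$|v+y|^2+|u|^2=|v|^2+|u+y|^2$. By concavity,
\[
 \bigl(\jv^2+|u+y|^2\bigr)^{\alpha/2}
 \leqslant\bigl(\langle v+y\rangle^2+\langle u\rangle^2\bigr)^{\alpha/2}
 \leqslant\langle v+y\rangle^\alpha+\tfrac12\langle u\rangle^\alpha .
\]
After translating and rescaling $y$ in its plane, we get
\[
 Q^+(M,M)(v)\leqslant C\int_{\R^3}\frac{M(u)^{1/2}}{|v-u|}\dd u\;\cdot\;
 \jv^2\int_{\R^2}\e^{-\jv^\alpha\langle y\rangle^\alpha}\dd y .
\]
The first integral is at most $C/\jv$. The second is at most $CM(v)$, because
$\jv^\alpha\langle y\rangle^\alpha\geqslant\jv^\alpha+\langle y\rangle^\alpha-1$.
\end{proof}

\subsection{Construction of regularized solutions}

\begin{lemma}\label{lem:compact}
Suppose that $Yu_n=\dv_vE_n+F_n$, where $u_n$, $\nabla_vu_n$, $E_n$ and $F_n$ are bounded
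in $L^1_{\rm loc}$. Then $(u_n)$ is relatively compact in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
For a cutoff $\eta$, we have $(Y-\Delta_v)(\eta u_n)=\dv_vE_n'+F_n'$, where $E_n'$ and
$F_n'$ are bounded in $L^1$ and supported in a fixed compact set. Represent $\eta u_n$ by
Kolmogorov's fundamental solution. At time $t$ this kernel has $L^1$ norm one, and its
gradient in the initial velocity has $L^1$ norm $Ct^{-1/2}$. The times $t<\epsilon$
therefore contribute $O(\sqrt\epsilon)$ in $L^1$. The rest of the kernel is smooth and
defines a compact operator.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $n$ and every probability density $f_0$ with
$N^{-1}\mu\leqslant f_0\leqslant N\mu$, there is a regularized solution with index $n$
and initial value $f_0$.
\end{lemma}

\begin{proof}
It suffices to work on $[0,1]$ and then repeat. Given $F\geqslant0$, let $\vartheta_F$ be
the factor $\vartheta$ computed from $F$. Consider the linear problem with datum $f_0$
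\[
 Yf=\sB f+\kappa\vartheta_F\bigl(Q_n^+(F,F)-f\nu_n[F]\bigr)
 \qquad\text{or}\qquad
 Yf=\sB f+\kappa\vartheta_FQ_n(F,f).
\]
The collision coefficients vanish for $|v|\geqslant2n$. Thanks to $\vartheta_F$, they are
bounded by a constant $C_n$ independent of $F$, together with their first
$v$-derivatives in case (L). In case (B) we also have
$\vartheta_FQ_n^+(F,F)\leqslant C_n\|F(t)/\mu\|_{L^\infty}\,\mu$. Indeed, by symmetry we may
restrict to $\omega\cdot z\geqslant0$, where $v_*\mapsto v_*'$ is injective with Jacobian
at least $1/8$.

In the unknown $q=f/\mu$, this is a variational problem in $L^2(\mu\dd x\dd v)$. Its form
is bounded and satisfies G\r arding's inequality for the norm whose square is
$\int(q^2+\jv^s|\nabla q|^2)\mu$. The theorem of J.-L.~Lions gives a solution, as in
\cite[Appendix~A]{Degond86}. The chain rule gives uniqueness, continuity in time and the
comparison principle. For a sufficiently large $\gamma=\gamma(\Theta,n)$, the map
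$F\mapsto f$ therefore preserves the closed convex set
\[
 \{F:\ N^{-1}\e^{-\gamma t}\mu\leqslant F\leqslant N\e^{\gamma t}\mu\}
 \subset L^1((0,1)\times\T^3\times\R^3).
\]
This map is compact by Lemma~\ref{lem:compact} and continuous by uniqueness. Schauder's
theorem gives a fixed point, which has unit mass because $Q_n$ and $\sB$ conserve mass.
\end{proof}

\subsection{Smoothness of bounded solutions}

We use two interior estimates for bounded weak solutions, with $\nabla_vu\in L^2$, of
\[
 \sP u:=Yu-\mathbf a:\nabla_v^2u-\mathbf b\cdot\nabla_vu=F
\]
in the cylinder $(-1,0]\times B_1\times B_1$. The matrix $\mathbf a$ is uniformly
elliptic, and $\mathbf a$, $\nabla_v\mathbf a$, $\mathbf b$ are bounded. H\"older norms
are Euclidean, and those on the left are taken on a smaller cylinder.
\begin{itemize}
\item[(a)] \cite{GIMV19} For some $\theta>0$,
$\|u\|_{C^\theta}\leqslant C(\|u\|_{L^\infty}+\|F\|_{L^\infty})$.
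\item[(b)] \cite{HS20,IM21} If $\mathbf a,\mathbf b,F\in C^\theta$, then for some
$\theta'>0$,
\[
 \|u\|_{C^{2/3}}+\|\nabla_vu\|_{C^{\theta'}}+\|\nabla_v^2u\|_{C^{\theta'}}
 \leqslant C\bigl(\|u\|_{L^\infty}+\|F\|_{C^\theta}\bigr).
\]
\end{itemize}
The constants depend on the ellipticity and on the stated norms of the coefficients. The
following bootstrap is that of \cite{HS20,IM21}.

\begin{lemma}\label{lem:bootstrap}
Let $0\leqslant f\leqslant2M$ solve \eqref{eq:main} for $t>T$, with
$\nabla_vf\in L^2_{\rm loc}$. Then $f$ is smooth, and
$\jv^k|\nabla^m_{t,x,v}f|\leqslant C(\Theta,k,m,T'-T)$ for $t\geqslant T'>T$.
\end{lemma}

\begin{proof}
Let $\sS^\theta$ be the class of functions $u$ such that
$\jv^ku\in C^\theta(\{t\geqslant T'\})$ for all $k$ and all $T'>T$. For $\theta=0$ we use
$L^\infty$, and we put $\sS^+:=\bigcup_{\theta>0}\sS^\theta$. All bounds below are
quantitative.

The equation reads $\sP f=\mathbf cf+N(f,f)$. The functions $\mathbf b(v)$ and
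$\mathbf c(v)$ come from $\sB$; they are smooth, and their derivatives grow polynomially.
In case (B), $\mathbf a=\sigma\jv^sI_3$ and $N(f,f)=\kappa Q(f)$. In case (L),
$\mathbf a=\sigma\jv^sI_3+\kappa\,a*f$ and $N(f,f)=8\pi\kappa f^2$, and both $a*f$ and
$\nabla_v(a*f)$ are bounded. The bilinear maps $N$ and $(F,G)\mapsto(a*F):G$ commute with
translations and send $\sS^0\times\sS^0$ to $\sS^0$. Hence they also preserve
$\sS^\theta$ for $0<\theta<1$.

Near a point $(t_0,x_0,v_0)$ we use the coordinates
\[
 (t_0+\ell t,\ x_0+\ell tv_0+\ell rx,\ v_0+rv),\qquad
 r=c\langle v_0\rangle^{-1},\quad\ell=r^2\langle v_0\rangle^{-s},
\]
with $c$ small in terms of $T'-T$. The transformed operator satisfies the hypotheses of
(a) uniformly in $v_0$, and returning to the original variables costs only a power of
$\langle v_0\rangle$. Thus $f\in\sS^+$. The coefficients are then H\"older continuous, and
(b) gives the following rule:
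\begin{equation}\label{eq:rule}
 u\in\sS^0,\ \ \sP u\in\sS^+\quad\Longrightarrow\quad
 u\in\sS^{2/3},\ \ \nabla_vu,\nabla_v^2u\in\sS^+ .
\end{equation}
We call $u$ \emph{good} if it satisfies the conclusion of \eqref{eq:rule}. In particular,
$f$ is good.

Suppose that all $x$-derivatives of $f$ of order at most $m$ are good. Let $u$ be one of
order $m$, and let $\delta_y$ denote the increment by $y$ in $x$. By the Leibniz rule,
$\sP\delta_yu$ is the sum of $\mathbf c\,\delta_yu$ and of bilinear terms. In each of
these, one factor belongs to $\sS^+$. The other is either $\delta_y\partial_x^\gamma f$
with $|\gamma|\leqslant m$, or $\delta_y\nabla_v^2\partial_x^\gamma f$ with
$|\gamma|<m$. So $|y|^{-1/2}\sP\delta_yu$ is bounded in some $\sS^\theta$ with
$\theta>0$. By \eqref{eq:rule}, $|y|^{-1/2}\delta_yu$ is bounded in $\sS^{2/3}$. The second
differences of $u$ in $x$ are therefore $O(|y|^{7/6})$ with every weight, and
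interpolation gives $\nabla_xu\in\sS^+$. Repeating the argument with
$|y|^{-1}\delta_yu$ and letting $y\to0$, we see that $\nabla_xu$ is good.

Finally, we induct on the number of $v$-derivatives and, when this number is fixed, on
the number of $x$-derivatives. If $u$ is good, then $\partial_{v_i}u$ and its
$v$-gradient belong to $\sS^+$. Every term of $\sP\partial_{v_i}u$, including the
commutator $-\partial_{x_i}u$, belongs to $\sS^+$ by the induction hypothesis. Hence
$\partial_{v_i}u$ is good. The time derivatives are obtained from the equation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV02} R.~Alexandre and C.~Villani, On the Boltzmann equation for long-range
interactions, \emph{Comm. Pure Appl. Math.} \textbf{55} (2002).

\bibitem{BCGJVY26} J.~Bedrossian, J.~Chen, M.~P.~Gualdani, S.~Ji, V.~Vicol and J.~Yang,
Finite time singularities in the Landau equation with very hard potentials,
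arXiv:2602.05981.

\bibitem{Caffarelli92} L.~Caffarelli, The regularity of mappings with a convex potential,
\emph{J. Amer. Math. Soc.} \textbf{5} (1992).

\bibitem{Cordero99} D.~Cordero-Erausquin, Sur le transport de mesures p\'eriodiques,
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{329} (1999).

\bibitem{Degond86} P.~Degond, Global existence of smooth solutions for the
Vlasov--Fokker--Planck equation in $1$ and $2$ space dimensions,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{19} (1986).

\bibitem{DHJ24} L.~Desvillettes, L.-B.~He and J.-C.~Jiang, A new monotonicity formula for
the spatially homogeneous Landau equation with Coulomb potential and its applications,
\emph{J. Eur. Math. Soc.} \textbf{26} (2024).

\bibitem{DL88} R.~J.~DiPerna and P.-L.~Lions, On the Fokker--Planck--Boltzmann equation,
\emph{Comm. Math. Phys.} \textbf{120} (1988).

\bibitem{DL89} R.~J.~DiPerna and P.-L.~Lions, On the Cauchy problem for Boltzmann
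equations: global existence and weak stability, \emph{Ann. of Math.} \textbf{130} (1989).

\bibitem{DMS15} J.~Dolbeault, C.~Mouhot and C.~Schmeiser, Hypocoercivity for linear kinetic
equations conserving mass, \emph{Trans. Amer. Math. Soc.} \textbf{367} (2015).

\bibitem{DHWY17} R.~Duan, F.~Huang, Y.~Wang and T.~Yang, Global well-posedness of the
Boltzmann equation with large amplitude initial data,
\emph{Arch. Ration. Mech. Anal.} \textbf{225} (2017).

\bibitem{GPV09} I.~M.~Gamba, V.~Panferov and C.~Villani, Upper Maxwellian bounds for the
spatially homogeneous Boltzmann equation, \emph{Arch. Ration. Mech. Anal.}
\textbf{194} (2009).

\bibitem{GH26} W.~Golding and C.~Henderson, Global smooth solutions to the inhomogeneous
Landau--Fermi--Dirac equation, arXiv:2608.31071.

\bibitem{GHS26} W.~Golding, C.~Henderson and L.~Silvestre, Pointwise bounds and
obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.

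\bibitem{GGIV22} F.~Golse, M.~P.~Gualdani, C.~Imbert and A.~Vasseur, Partial regularity in
time for the space-homogeneous Landau equation with Coulomb potential,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{55} (2022).

\bibitem{GIMV19} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, Harnack inequality for
kinetic Fokker--Planck equations with rough coefficients and application to the Landau
equation, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{19} (2019).

\bibitem{GIS23} F.~Golse, C.~Imbert and L.~Silvestre, Partial regularity in time for the
space-homogeneous Boltzmann equation with very soft potentials, preprint, 2023.

\bibitem{GS25} N.~Guillen and L.~Silvestre, The Landau equation does not blow up,
\emph{Acta Math.} \textbf{234} (2025).

\bibitem{Guo02} Y.~Guo, The Landau equation in a periodic box,
\emph{Comm. Math. Phys.} \textbf{231} (2002).

\bibitem{HZ26} Z.~Hao and X.~Zhang, Harnack estimates for nondivergence kinetic equations,
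arXiv:2609.15534.

\bibitem{HJKLP26} L.~He, J.-C.~Jiang, J.-I.~Kim, D.~Lee and S.~Park, A kinetic
concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.

\bibitem{HS20} C.~Henderson and S.~Snelson, $C^\infty$ smoothing for weak solutions of the
inhomogeneous Landau equation, \emph{Arch. Ration. Mech. Anal.} \textbf{236} (2020).

\bibitem{IM21} C.~Imbert and C.~Mouhot, The Schauder estimate in kinetic theory with
application to a toy nonlinear model, \emph{Ann. H. Lebesgue} \textbf{4} (2021).

\bibitem{IS22} C.~Imbert and L.~Silvestre, Global regularity estimates for the Boltzmann
equation without cut-off, \emph{J. Amer. Math. Soc.} \textbf{35} (2022).

\bibitem{Leray34} J.~Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace,
\emph{Acta Math.} \textbf{63} (1934).

\bibitem{Lions94} P.-L.~Lions, On Boltzmann and Landau equations,
\emph{Philos. Trans. Roy. Soc. London Ser. A} \textbf{346} (1994).

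\bibitem{LMM26} A.~Loher, C.~Mooney and C.~Mouhot, D\"oblin--Fourier cancellation and
kinetic Aleksandrov estimates, arXiv:2610.03083.

\bibitem{LMMNSZ26} A.~Loher, C.~Mooney, C.~Mouhot, L.~Niebel, L.~Silvestre and Y.~Zhu,
An Aleksandrov estimate for kinetic equations with rough coefficients, arXiv:2610.13921.

\bibitem{Lu26} J.~Lu, A sharp hypocoercive entropy decay estimate for underdamped Langevin
dynamics, preprint, 2026.

\bibitem{OpenAI26} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation,
preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OV00} F.~Otto and C.~Villani, Generalization of an inequality by Talagrand and
links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} \textbf{173} (2000).

\bibitem{Serre18} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{35} (2018).

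\bibitem{Serre19} D.~Serre, Compensated integrability. Applications to the Vlasov--Poisson
equation and other models of mathematical physics,
\emph{J. Math. Pures Appl.} \textbf{127} (2019).

\bibitem{Ukai74} S.~Ukai, On the existence of global solutions of mixed problem for
non-linear Boltzmann equation, \emph{Proc. Japan Acad.} \textbf{50} (1974).

\bibitem{Villani96} C.~Villani, On the Cauchy problem for Landau equation: sequential
stability, global existence, \emph{Adv. Differential Equations} \textbf{1} (1996).

\bibitem{Zhu26} Y.~Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann
equation in space dimension one, arXiv:2612.02164.

\end{thebibliography}

\end{document}
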